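\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\SQ}{\mathsf{S}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}

\title{Absence of critical slowing down for cluster algorithms\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

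\begin{abstract}
Cluster algorithms were invented to overcome the slowing down of Monte Carlo simulations at critical points. We prove that they do so, up to logarithmic factors, for the critical Ising model with free boundary conditions on $\Z^d$ in high dimensions. For $d\ge6$, the single-bond dynamics of the random-cluster representation has polylogarithmic relaxation time and reaches equilibrium from the empty configuration in polylogarithmically many sweeps. The critical Ising model can therefore be sampled in nearly linear time. For $d\ge8$, the Swendsen--Wang algorithm decorrelates all bounded observables, and mixes from every warm start, in polylogarithmically many steps. For all $d\ge5$, its integrated autocorrelation time for the energy is bounded uniformly in the volume. The first two results follow from bounds, valid on every bounded-degree graph, in terms of the triangle and square diagrams of the two-point function.
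\end{abstract}

\section{Introduction}\label{sec:intro}

We pursue two related goals. The first is to show that cluster algorithms can remove critical slowing down. At the critical temperature, single-spin dynamics for the Ising model in a box of side $L$ needs a number of sweeps which grows at least like a power of $L$. The algorithms of Sweeny \cite{Sweeny}, Swendsen and Wang \cite{SW} and Wolff \cite{Wolff} work instead with the random-cluster representation, and are much faster in simulations. Cohen-Alloro and Peled \cite{CP}, who place such algorithms in a general framework of reflection transformations, mention this speed-up near critical points, but the rigorous bounds they quote \cite{Ullrich,GJ} are only polynomial. We prove that in high dimensions, with free boundary conditions, no power of $L$ remains at the critical point.

The second goal is to establish the equilibrium inequalities responsible for this. It is proposed in \cite[Section 6]{CP} that covariances be controlled through the geometry of the clusters on which the algorithm acts. We prove inequalities in this spirit for the Ising model. They show that the state of an edge is correlated with an observable only through edges which touch its cluster, each weighted by the two-point function. Critical clusters in high dimensions are thin enough for the total weight to be small.

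Much is known about these algorithms in other regimes. Guo and Jerrum \cite{GJ} proved polynomial mixing on all graphs, and Feng, Guo and Zhang \cite{FGZ} recently gave an $\widetilde O(n^2)$-time sampler for zero-field ferromagnets on $n$ vertices. Nearly linear running times are known under strong spatial mixing \cite{BCPSV}, with an external field \cite{FY,CJMYZ}, and at the tree uniqueness threshold \cite{Miao}. None of these covers the critical point of $\Z^d$. There, Lubetzky and Sly \cite{LS} ($d=2$) and Bauerschmidt and Dagallier \cite{BD} ($d\ge5$) obtained polynomial bounds for single-spin dynamics. In the opposite direction, Li and Sokal \cite{LiSokal} showed that the autocorrelation time of the Swendsen--Wang algorithm is at least a multiple of the specific heat; see \cite{OS} for the long-standing question of when this is sharp. On the complete graph the algorithm needs order $n^{1/4}$ steps at criticality \cite{LNNP}, and the mean-field analyses \cite{RTK,PBKD} led to the prediction that it slows down polynomially, with dynamic exponent $z=1$, in high dimensions. Our results show that with free boundary conditions the exponent is $0$. We are not aware of an earlier subpolynomial bound for these algorithms at the critical point of $\Z^d$ for any $d\ge3$.

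\subsection{The Ising model and its cluster algorithms}

Let $G=(V,E)$ be a finite, connected, simple graph with $n\ge2$ vertices and maximal degree at most $\Delta$. Let $0<\beta_0\le\beta\le\beta_1$. Throughout, $C$ and $c$ denote positive constants which depend only on $\Delta,\beta_0,\beta_1$ and may change from line to line. Set
\[
p:=1-e^{-2\beta},\qquad t:=\tanh\beta=\frac{p}{2-p}.
\]
The \emph{Ising measure} $\mu$ on $\sigma\in\{-1,1\}^V$ and the \emph{random-cluster measure} $\phi$ on $\omega\subseteq E$ are given by
\[
\mu(\sigma)\propto\exp\Big(\beta\sum_{uv\in E}\sigma_u\sigma_v\Big),\qquad
\phi(\omega)\propto p^{|\omega|}(1-p)^{|E\setminus\omega|}2^{k(\omega)},
\]
where $k(\omega)$ is the number of connected components, or \emph{clusters}, of $(V,\omega)$. Edges of $\omega$ are called \emph{open}. We also write $\mu(\cdot)$ and $\phi(\cdot)$ for expectations.

The two measures are the marginals of the Edwards--Sokal coupling \cite{ES}. Given $\sigma$, each edge with equal spins at its endpoints is open independently with probability $p$, and the other edges are closed. Given $\omega$, the clusters receive independent uniform signs. The two-point function is
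\[
g(x,y):=\mu(\sigma_x\sigma_y)=\phi(x\lr y),
\]
where $x\lr y$ means that $x$ and $y$ lie in the same cluster. We regard $g$ as a matrix, write $g^j$ for its matrix powers, and define the \emph{triangle} and \emph{square diagrams}
\[
\TT:=\max_{x\in V}g^3(x,x),\qquad \SQ:=\max_{x\in V}g^4(x,x).
\]

\subsubsection{The single-bond dynamics}

In the \emph{single-bond dynamics}, also called Sweeny's algorithm or the random-cluster Glauber dynamics, each edge is resampled at rate $1$ from its conditional distribution under $\phi$ given the other edges. One unit of time thus corresponds to one sweep. The \emph{relaxation time} is the inverse of the spectral gap. The following is our main result.

\begin{theorem}\label{thm:main}
The relaxation time of the single-bond dynamics is at most $C\TT\log n$. Moreover, if $\nu_s$ is its distribution at time $s$ when started from $\omega=\emptyset$, then for all $0<\eps<1$,
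\[
\|\nu_s-\phi\|_{\mathrm{TV}}\le\eps\qquad\text{whenever }s\ge C\TT\log^2(n/\eps).
\]
\end{theorem}

An update requires deciding whether the endpoints of an edge are connected. This takes amortized time $O(\log^2n)$ with the data structure of Holm, de Lichtenberg and Thorup \cite{HLT}. Assigning signs to the clusters at the end, one obtains a sample within total variation distance $\eps$ of $\mu$ in expected time $Cn\TT\log^4(n/\eps)$.

\subsubsection{The Swendsen--Wang algorithm}

One step of the \emph{Swendsen--Wang algorithm} samples $\omega$ given $\sigma$ and then a new $\sigma$ given $\omega$. Denote its transition matrix by $P$.

\begin{theorem}\label{thm:SW}
Let $0<\eps<1$, $M\ge1$ and $k\ge C\TT\SQ\log^4(nM/\eps)$. Then
\[
|\Cov_\mu(f_1,P^kf_2)|\le\eps\|f_1\|_\infty\|f_2\|_\infty\qquad\text{for all }f_1,f_2:\{-1,1\}^V\to\mathbb{R},
\]
and $\|\nu P^k-\mu\|_{\mathrm{TV}}\le\eps$ for every initial distribution satisfying $\nu\le M\mu$.
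\end{theorem}

The theorem applies to all observables, local or not, and the error may be any inverse power of $n$. It does not bound the mixing time from the worst initial configuration; see Section~\ref{sec:discussion}.

\subsection{The critical point of the lattice}

Now let $G$ be a finite connected subgraph of $\Z^d$, so that $\mu$ has free boundary conditions. Let $\beta_c$ be the critical inverse temperature of $\Z^d$ and take $\beta_c/2\le\beta\le\beta_c$. Constants then depend only on $d$. The infrared bound \cite{FSS}, in its pointwise form (see \cite{DC}), and the monotonicity of $g$ in the graph give, for $d\ge3$,
\begin{equation}\label{eq:IR}
g(x,y)\le C\langle x-y\rangle^{2-d},\qquad\text{where }\langle x\rangle:=1+\|x\|_\infty .
\end{equation}
Hence $g^2(x,y)\le C\langle x-y\rangle^{4-d}$ for $d\ge5$. As $G$ has diameter at most $n$, it follows that $\TT\le C$ for $d\ge7$ and $\TT\le C\log n$ for $d=6$, while $\SQ\le C$ for $d\ge9$ and $\SQ\le C\log n$ for $d=8$.

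\begin{corollary}\label{cor:lattice}
The following hold uniformly over finite connected subgraphs of $\Z^d$ and $\beta_c/2\le\beta\le\beta_c$.
\begin{enumerate}
\item[(i)] For $d\ge7$, the single-bond dynamics has relaxation time at most $C\log n$. Started from the empty configuration, it is within distance $\eps$ of equilibrium after time $C\log^2(n/\eps)$. The Ising measure can be sampled to accuracy $\eps$ in expected time $Cn\log^4(n/\eps)$.
\item[(ii)] For $d\ge9$, the conclusions of Theorem~\ref{thm:SW} hold after $C\log^4(nM/\eps)$ Swendsen--Wang steps.
\end{enumerate}
With an additional factor of $\log n$ in each bound, (i) holds for $d=6$ and (ii) holds for $d=8$.
\end{corollary}

For comparison, the relaxation time of single-spin dynamics is at least $c\Var_\mu(\sum_x\sigma_x)/n$, and this diverges polynomially in the same setting, for boxes at $\beta=\beta_c$. The threshold $6$ in (i) is the upper critical dimension of the random-cluster representation \cite{EGPS}.

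Our last result reaches every dimension above four and loses no logarithms. It concerns sums of local observables. The \emph{integrated autocorrelation time} of a non-constant $h$ is
\[
\tau_{\mathrm{int}}(h):=\frac12+\sum_{k\ge1}\frac{\Cov_\mu(h,P^kh)}{\Var_\mu(h)}.
\]
It determines the statistical error of a time average of $h$, and is the quantity usually reported in simulations. Write $\sigma_A:=\prod_{x\in A}\sigma_x$.

\begin{theorem}\label{thm:local}
Let $d\ge5$, let $G$ be a finite connected subgraph of $\Z^d$ and let $\beta_c/2\le\beta\le\beta_c$. Let $D\ge1$ be an integer and let $h=\sum_Ac_A\sigma_A$ be non-zero, the sum being over non-empty $A\subseteq V$ of $\ell^\infty$-diameter at most $D$. Then, for the Swendsen--Wang algorithm,
\[
\tau_{\mathrm{int}}(h)\le C(d,D)\,\frac{n\max_Ac_A^2}{\sum_Ac_A^2}.
\]
In particular, the energy $h=\sum_{uv\in E}\sigma_u\sigma_v$ satisfies $\tau_{\mathrm{int}}(h)\le C(d)$.
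\end{theorem}

Since the specific heat is bounded away from zero, the Li--Sokal bound for the energy is thus sharp up to a constant factor in all dimensions $d\ge5$, with free boundary conditions.

\section{Graphical representations and path swapping}\label{sec:tools}

This section collects the tools shared by the three proofs. Let $\vec E$ contain both orientations of every edge, let $\cC_u$ be the cluster of $u$ and let $\oplus$ denote symmetric difference. For a function $F$ of $\omega$ set
\[
\nabla_eF(\omega):=F(\omega\cup\{e\})-F(\omega\setminus\{e\}),\qquad \cD(F):=\sum_{e\in E}\phi\big((\nabla_eF)^2\big).
\]

\medskip\noindent{\bf Standard inequalities.}
We shall need the random-cluster measure on a finite multigraph $H$ with edge weights $t_e\in(0,1]$,
\[
\phi_H(\omega)\propto2^{k(\omega)}\prod_{e\in\omega}(2t_e)\prod_{e\notin\omega}(1-t_e).
\]
Weights equal $t$ unless stated otherwise, and then $\phi_G=\phi$. Given the other edges, $e$ is open with probability $2t_e/(1+t_e)$ if its endpoints are connected without it, and with probability $t_e$ otherwise. For $t_e=t$ these probabilities are $p$ and $t$.

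The following consequences are standard \cite{Grimmett}; weights equal to $1$ are covered by continuity. First, $\phi_H$ satisfies the FKG inequality. In particular,
\begin{equation}\label{eq:neighbour}
g(x,u)\ge t\,g(x,v)\qquad\text{for }uv\in E.
\end{equation}
Second, for a subgraph $\Gamma$ of $H$, let $\psi_\Gamma$ be the law obtained by sampling $\phi_\Gamma$ on $\Gamma$ and opening each remaining edge $e$ of $H$ independently with probability $t_e$. By Holley's inequality,
\begin{equation}\label{eq:holley}
\psi_\Gamma\text{ is stochastically increasing in }\Gamma.
\end{equation}
In particular, connection probabilities under $\phi_\Gamma$ increase with $\Gamma$. Third, given $\cC_u$, the edges not touching $\cC_u$ follow the random-cluster measure of the remaining subgraph. Thus, for $B\subseteq V$,
\begin{equation}\label{eq:markov}
\phi(B\subseteq\cC_v\mid\cC_u)\le\phi(B\subseteq\cC_v)\qquad\text{on the event }\{u\nlr v\}.
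\end{equation}
We also use the Gaussian inequalities of Lebowitz \cite{Lebowitz} and Newman \cite{Newman}:
\begin{align}
\mu(\sigma_x\sigma_y\sigma_z\sigma_w)&\le g(x,y)g(z,w)+g(x,z)g(y,w)+g(x,w)g(y,z),\label{eq:lebowitz}\\
\mu\big(e^{\sum_xa_x\sigma_x}\big)&\le\exp\Big(\tfrac12\sum_{x,y}a_xg(x,y)a_y\Big)\qquad\text{for }a\in[0,\infty)^V.\label{eq:newman}
\end{align}

\medskip\noindent{\bf Even subgraphs.}
For a set of edges $\eta$ of $H$, let $\partial\eta$ be its set of odd-degree vertices and let $t^\eta:=\prod_{e\in\eta}t_e$. Call $\eta$ \emph{even} if $\partial\eta=\emptyset$, and put $Z(H):=\sum_{\partial\eta=\emptyset}t^\eta$. Let $\xi$ contain each edge $e$ independently with probability $t_e$ and write $\overline F(\eta):=\E F(\eta\cup\xi)$. Let $\cF_A$ be the event that every cluster contains an even number of vertices of $A$. The next lemma is the coupling of Grimmett and Janson \cite{GrimmettJanson}, with sources as in \cite{ADTW}.

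\begin{lemma}\label{lem:even}
For every function $F$ and set of vertices $A$,
\[
\frac1{Z(H)}\sum_{\partial\eta=A}t^\eta\,\overline F(\eta)=\phi_H(F\one_{\cF_A}).
\]
\end{lemma}

\begin{proof}
The coefficient of $F(\omega)$ in the sum is $t^\omega\prod_{e\notin\omega}(1-t_e)$ times the number of $\eta\subseteq\omega$ with $\partial\eta=A$. This number is $2^{|\omega|-|V(H)|+k(\omega)}\one_{\cF_A}(\omega)$. The two sides therefore agree up to a factor independent of $F$ and $A$. Taking $F=1$ and $A=\emptyset$ shows that the factor is $1$.
\end{proof}

\medskip\noindent{\bf Path swapping.}
Our first covariance inequality is proved by exchanging a path between two independent configurations, one edge at a time. This is the unwinding argument of Jerrum and Sinclair \cite{JS}, which was transferred to the random-cluster model in \cite{GJ} and is a relative of the cluster swapping reviewed in \cite[Section 2]{CP}. The point here is to retain what the sources say about both configurations.

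\begin{lemma}\label{lem:swap}
Let $A\subseteq V$ have even size and let $x\in A$. For every function $F$,
\begin{equation}\label{eq:swap}
|\Cov_\phi(F,\one_{\cF_A})|\le\sum_B\sum_{(u,v)\in\vec E}\phi\big(\cF_{(A\setminus B)\oplus\{u\}}\big)\,\phi\big(|\nabla_{uv}F|\,\one_{\cF_{B\oplus\{u\}}}\big),
\end{equation}
where $B$ runs over the subsets of $A$ of odd size which contain $x$. In particular, for all $x,y\in V$,
\begin{equation}\label{eq:swap2}
|\Cov_\phi(F,\one_{x\lr y})|\le\sum_{(u,v)\in\vec E}g(u,y)\,\phi\big(|\nabla_{uv}F|\,\one_{x\lr u}\big).
\end{equation}
\end{lemma}

\begin{proof}
Give a pair of edge sets the weight $w(\eta,\eta'):=t^\eta t^{\eta'}/Z(G)^2$, and let $\Omega$ be the set of pairs with $\partial\eta=\emptyset$ and $\partial\eta'=A$. By Lemma~\ref{lem:even},
\[
\Cov_\phi(F,\one_{\cF_A})=\sum_{(\eta,\eta')\in\Omega}w(\eta,\eta')\big(\overline F(\eta')-\overline F(\eta)\big).
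\]
For each edge set $U$ with $\partial U=A$, fix edge-disjoint paths in $U$ which pair up the vertices of $A$, the first starting at $x$. List their oriented edges in order, path after path, as $(u_0,v_0),\dots,(u_{\ell-1},v_{\ell-1})$. Let $\gamma_i$ be the set of the first $i$ edges. Then $\partial\gamma_\ell=A$, and for $i<\ell$ we have $\partial\gamma_i=B\oplus\{u_i\}$ for some $B$ as in the statement.

Apply this to $U=\eta\oplus\eta'$. Replacing $(\eta,\eta')$ by $(\eta\oplus\gamma_i,\eta'\oplus\gamma_i)$ changes neither $U$ nor the weight. In particular, $(\eta,\eta')\mapsto(\eta'\oplus\gamma_\ell,\eta\oplus\gamma_\ell)$ is a weight-preserving involution of $\Omega$, so we may replace $\overline F(\eta')$ by $\overline F(\eta\oplus\gamma_\ell)$ in the last display. Telescoping gives
\[
|\Cov_\phi(F,\one_{\cF_A})|\le\sum_{(\eta,\eta')\in\Omega}\sum_{i<\ell}w(\eta,\eta')\,\overline{|\nabla_{u_iv_i}F|}(\eta\oplus\gamma_i).
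\]
The map $(\eta,\eta',i)\mapsto(\eta\oplus\gamma_i,\eta'\oplus\gamma_i,(u_i,v_i))$ is injective, since its image determines $U$ and then $i$. Its first two coordinates have boundaries $B\oplus\{u_i\}$ and $(A\setminus B)\oplus\{u_i\}$. Summing over all pairs with such boundaries and applying Lemma~\ref{lem:even} to each coordinate proves \eqref{eq:swap}. The case $A=\{x,y\}$ is \eqref{eq:swap2}, which is trivial when $x=y$.
\end{proof}

\medskip\noindent{\bf Reflecting the clusters.}
For a function $f$ of the spins, let $\Pi f(\omega):=\E(f\mid\omega)$ in the Edwards--Sokal coupling. Then $P=\Pi^*\Pi$, so $P$ is self-adjoint with spectrum in $[0,1]$. Its Dirichlet form is
\begin{equation}\label{eq:SWform}
\cE(f):=\mu\big(f(f-Pf)\big)=\phi\big(\Var(f\mid\omega)\big)=\Var_\mu(f)-\Var_\phi(\Pi f).
\end{equation}
Let $\epsilon_\cC$ be the sign of the cluster $\cC$. For distinct clusters put $\hat f_\omega(\cC,\cC'):=\E(f\epsilon_\cC\epsilon_{\cC'}\mid\omega)$. Given $\omega$, the products $\epsilon_\cC\epsilon_{\cC'}$ over unordered pairs are orthonormal and have mean zero. By Bessel's inequality,
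\begin{equation}\label{eq:bessel}
\phi\Big(\sum_{\{\cC,\cC'\}}\hat f_\omega(\cC,\cC')^2\Big)\le\cE(f).
\end{equation}
Let $e=uv$. If $u\lr v$ in $\omega\setminus\{e\}$ then $\nabla_e\Pi f(\omega)=0$. If $u\nlr v$ in $\omega$, then opening $e$ amounts to conditioning on $\epsilon_{\cC_u}=\epsilon_{\cC_v}$, and we have
\begin{equation}\label{eq:merge}
\nabla_e\Pi f(\omega)=\hat f_\omega(\cC_u,\cC_v),\qquad \phi(\omega\cup\{e\})=\frac t{1-t}\,\phi(\omega).
\end{equation}
Define the \emph{contact number} $\kappa_{uv}$ to be the number of edges between $\cC_u$ and $\cC_v$ if $u\nlr v$, and to be $0$ otherwise. It counts how many of the gradients in \eqref{eq:merge} correspond to the same term of \eqref{eq:bessel}.

\section{Local observables in dimensions five and higher}\label{sec:local}

This section proves Theorem~\ref{thm:local}, and constants may depend on $D$. We begin with a bound on contact numbers, obtained by combining the fluctuation argument of Aizenman, Kesten and Newman \cite{AKN} with the reflection of clusters. For $X\subseteq V$, let $\kappa_X(\cC,\cC')$ be the number of edges between $\cC\cap X$ and $\cC'\cap X$.

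\begin{lemma}\label{lem:AKN}
Let $X\subseteq V$ and $s>0$. With $\phi$-probability at least $1-C|X|^2e^{-2s}$, every cluster $\cC$ satisfies
\[
\sum_{\cC'\ne\cC}\kappa_X(\cC,\cC')^2\le8\Delta p^{-2}s\,|\cC\cap X|.
\]
\end{lemma}

\begin{proof}
In the Edwards--Sokal coupling, let $Q(\cC)$ be the sum of $\one_{e\in\omega}-p$ over the edges $e$ which touch $\cC$, have both endpoints in $X$, and have equal spins at their endpoints. Condition on $\sigma$ and explore the cluster of a vertex $x\in X$ edge by edge. This exhibits $Q(\cC_x)$ as the sum of the first $m$ terms of an i.i.d.\ sequence of centered Bernoulli variables, for a random $m\le\Delta|\cC_x\cap X|$. By Hoeffding's inequality and a union bound over $x$ and $m$, the event
\[
\mathcal B:=\big\{Q(\cC)^2>s\Delta|\cC\cap X|\text{ for some cluster }\cC\big\}
\]
has probability at most $2\Delta|X|^2e^{-2s}$.

Now condition on $\omega$ instead. Then $Q(\cC)$ equals a constant minus $\frac p2\sum_{\cC'\ne\cC}\kappa_X(\cC,\cC')\epsilon_\cC\epsilon_{\cC'}$. The last sum is symmetric, has variance $v:=\sum_{\cC'\neq\cC}\kappa_X(\cC,\cC')^2$ and has fourth moment at most $3v^2$. By the Paley--Zygmund inequality and symmetry, $Q(\cC)^2\ge p^2v/8$ with conditional probability at least $1/24$. Thus $\mathcal B$ has conditional probability at least $1/24$ whenever $\omega$ violates the conclusion of the lemma.
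\end{proof}

Set $Y_u:=\sum_{x\in\cC_u}\langle x-u\rangle^{2-d}$.

\begin{lemma}\label{lem:moment}
In the setting of Theorem~\ref{thm:local}, $\sum_{(u,v)\in\vec E}\phi(Y_u^2\kappa_{uv})\le Cn$.
\end{lemma}

\begin{proof}
Let $B_r(u)$ be the set of vertices of $G$ within $\ell^\infty$-distance $r$ of $u$, and let $N_{u,r}:=|\cC_u\cap B_r(u)|$. Summing over $r\in\{1,2,4,\dots\}$, we have $Y_u\le C\sum_rr^{2-d}N_{u,r}$. By the Cauchy--Schwarz inequality, $Y_u^2\le C\sum_rr^{4-2d+1/100}N_{u,r}^2$. It therefore suffices to show that
\begin{equation}\label{eq:scale}
r^{4-2d}\sum_{(u,v)\in\vec E}\phi(N_{u,r}^2\kappa_{uv})\le Cnr^{-1/20}.
\end{equation}
Put $R:=\lceil r^{21/20}\rceil$. Call an edge $(u',v')\in\cC_u\times\cC_v$ counted by $\kappa_{uv}$ \emph{far} if $\|u'-u\|_\infty>2R$, and \emph{near} otherwise.

Consider first the far edges. By \eqref{eq:markov} and \eqref{eq:IR}, given $\cC_u$ with $v\notin\cC_u$, the probability that $v\lr v'$ is at most $C\langle u-u'\rangle^{2-d}$. By \eqref{eq:lebowitz} and \eqref{eq:IR},
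\[
\phi(N_{u,r}^2\one_{u\lr u'})\le\sum_{x,y\in B_r(u)}\mu(\sigma_x\sigma_y\sigma_u\sigma_{u'})\le Cr^{d+2}\langle u-u'\rangle^{2-d}.
\]
Summing over $u'$, the far edges contribute at most $Cnr^{6-d}R^{4-d}$ to the left-hand side of \eqref{eq:scale}. This is at most $Cnr^{-1/20}$, since $d\ge5$.

For the near edges, partition $\Z^d$ into cubes of side $R$. Fix a cube which meets $V$ and let $X$ be the set of vertices of $G$ within distance $2R+1$ of it. The sum of $N_{u,r}^2$ times the number of near edges, over all $(u,v)$ with $u$ in the cube, is at most
\begin{equation}\label{eq:near}
\sum_\cC|\cC\cap X|^2\sum_{\cC'\ne\cC}\kappa_X(\cC,\cC')^2.
\end{equation}
This never exceeds $\Delta^2|X|^4$. Apply Lemma~\ref{lem:AKN} with $s$ a large multiple of $\log(2R)$, so that the exceptional probability is at most $|X|^{-3}$. The expectation of \eqref{eq:near} is then at most $C\log(2R)\,\phi(\sum_\cC|\cC\cap X|^3)+C|X|$.

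Let $m_X:=\sum_{x\in X}\sigma_x$, so that $\sum_\cC|\cC\cap X|^2=\E(m_X^2\mid\omega)$. Jensen's inequality, \eqref{eq:lebowitz} and \eqref{eq:IR} give
\[
\phi\Big(\sum_\cC|\cC\cap X|^3\Big)\le\phi\big(\E(m_X^2\mid\omega)^{3/2}\big)\le\mu(m_X^4)^{3/4}\le C(|X|R^2)^{3/2}\le C|X|R^{3+d/2}.
\]
The sizes $|X|$ sum to at most $Cn$. Hence the near edges contribute at most $Cnr^{4-2d}R^{3+d/2}\log(2R)$ to \eqref{eq:scale}. The exponent $4-2d+\frac{21}{20}(3+\frac d2)$ is at most $-\frac9{40}$ for $d\ge5$, and \eqref{eq:scale} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Normalize so that $\max_A|c_A|=1$. We have $\Pi h=\sum_Ac_A\one_{\cF_A}$, and only sets of even size contribute. For any $B\subseteq A$, the event $\cF_{B\oplus\{u\}}$ implies that $\cC_u$ meets $A$. Thus \eqref{eq:swap} and \eqref{eq:IR} show that, for every $F$,
\[
|\Cov_\phi(F,\Pi h)|\le C\sum_{(u,v)\in\vec E}\phi\big(|\nabla_{uv}F|\,Y_u\big).
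\]
Take $F=\Pi f$, so that the left-hand side is $|\Cov_\mu(f,Ph)|$. Using \eqref{eq:merge} and the bound $Y_u(\omega\cup\{uv\})\le Y_u(\omega)+CY_v(\omega)$, we obtain
\[
|\Cov_\mu(f,Ph)|\le C\phi\Big(\sum_{(u,v)\in\vec E:\,u\nlr v}\frac{|\hat f_\omega(\cC_u,\cC_v)|}{\sqrt{\kappa_{uv}}}\cdot Y_u\sqrt{\kappa_{uv}}\Big)\le C\sqrt{n\,\cE(f)},
\]
by the Cauchy--Schwarz inequality, \eqref{eq:bessel} and Lemma~\ref{lem:moment}. Choose $f:=\sum_{k\ge1}(P^kh-\mu(h))$. Then $\cE(f)$ and $\Cov_\mu(f,Ph)$ both equal $\sum_{k\ge2}\Cov_\mu(h,P^kh)$, so this sum is at most $Cn$. Consequently
\[
\tau_{\mathrm{int}}(h)\le\frac32+\frac{Cn}{\Var_\mu(h)}.
\]

As $\sum_Ac_A^2\le Cn$, it remains to check that $\Var_\mu(h)\ge c\sum_Ac_A^2$. Let $X$ be the intersection of $V$ with a coset of $(D+1)\Z^d$. Given the spins outside $X$, the spins in $X$ are independent and have variances at least $c$. Moreover, $h$ is an affine function of them, with coefficients $h_x:=\sum_{A\ni x}c_A\sigma_{A\setminus\{x\}}$. Each $h_x$ depends on boundedly many spins, and every configuration of these has probability at least $c$. Hence
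\[
\Var_\mu(h)\ge c\sum_{x\in X}\mu(h_x^2)\ge c\sum_{x\in X}\sum_{A\ni x}c_A^2.
\]
Averaging over the cosets finishes the proof.
\end{proof}

\section{Contacts between clusters and the Swendsen--Wang algorithm}\label{sec:SW}

Here we deduce Theorem~\ref{thm:SW} from Theorem~\ref{thm:main}. Ullrich \cite{Ullrich} showed that one Swendsen--Wang step is at least as effective as one single-bond update. By \eqref{eq:bessel} and \eqref{eq:merge}, it is as effective as a whole sweep, up to a factor given by the largest contact number. We control this number with a tree-graph inequality of the kind introduced by Aizenman and Newman \cite{AN} for independent percolation.

\begin{lemma}\label{lem:contact}
For every $uv\in E$ and integer $j\ge1$, $\phi(\kappa_{uv}>C\SQ j^2)\le e^{-j}$.
\end{lemma}

\begin{proof}
For $y\in V$ and $z\in V^j$, put $\tau_j(y;z):=\phi(z_1,\dots,z_j\in\cC_y)$. We first show that, for $j\ge2$,
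\begin{equation}\label{eq:tree}
\tau_j(y;z)\le C_0\sum_{x\in V}g(y,x)\sum_{\{I,J\}}\tau_{|I|}(x;z_I)\,\tau_{|J|}(x;z_J).
\end{equation}
Here $\{I,J\}$ runs over the partitions of $\{1,\dots,j\}$ into two non-empty sets, and $C_0$ does not depend on $j$.

Let $F$ be the indicator that $z_1,\dots,z_j$ lie in one cluster. By \eqref{eq:swap2},
\[
\tau_j(y;z)=\phi(F\one_{z_1\lr y})\le g(y,z_1)\phi(F)+\sum_{(x,x')\in\vec E}g(y,x)\,\phi(\nabla_{xx'}F).
\]
The first term is the summand of \eqref{eq:tree} with $x=z_1$ and $I=\{1\}$. Next, $\nabla_{xx'}F$ is the indicator that, once $xx'$ is closed, the clusters of $x$ and $x'$ are distinct and divide the $z_i$ between them, each receiving at least one. Therefore, by the second identity in \eqref{eq:merge} and by \eqref{eq:markov},
\[
\phi(\nabla_{xx'}F)\le\frac1{1-t}\sum_{(I,J)}\tau_{|I|}(x;z_I)\,\tau_{|J|}(x';z_J),
\]
the sum being over ordered partitions. The FKG inequality gives $\tau_{|J|}(x';z_J)\le t^{-1}\tau_{|J|}(x;z_J)$, and \eqref{eq:tree} follows.

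Define $V\times V^j$ matrices $R_j$ by letting $R_1$ be the identity and
\[
R_j(x;z):=C_0\sum_{\{I,J\}}(gR_{|I|})(x;z_I)\,(gR_{|J|})(x;z_J).
\]
By induction, $\tau_j\le gR_j$ entrywise. Up to a permutation of columns, each summand is the matrix $Q(R_{|I|}\otimes R_{|J|})$, where $Q(x;w,w'):=g(x,w)g(x,w')$. The symmetric matrix $QQ^{\top}$ has entries $(g^2(x,x'))^2$ and row sums $g^4(x,x)\le\SQ$. Hence $\|Q\|\le\sqrt\SQ$ in the $\ell^2$ operator norm. It follows that
\[
\|R_j\|\le(C_0\sqrt\SQ)^{j-1}b_j,\qquad\text{where }b_1=1,\quad b_j=\sum_{\{I,J\}}b_{|I|}b_{|J|}.
\]
The number $b_j$ counts rooted binary trees with $j$ labelled leaves, so $b_j=(2j-3)!!\le(2j)^j$. Each row of $g$ has squared norm $g^2(y,y)\le\SQ$. Thus
\[
\sum_{z\in V^j}\tau_j(y;z)^2\le(C\SQ j^2)^j.
\]
Finally, by \eqref{eq:markov} and the Cauchy--Schwarz inequality,
\[
\phi(\kappa_{uv}^j)\le\sum_{(u_1,v_1),\dots,(u_j,v_j)\in\vec E}\tau_j(u;u_1,\dots,u_j)\,\tau_j(v;v_1,\dots,v_j)\le\Delta^j(C\SQ j^2)^j.
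\]
The lemma follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SW}]
Let $\|f\|_\infty\le1$. By \eqref{eq:merge}, \eqref{eq:bessel} and Lemma~\ref{lem:contact},
\[
\cD(\Pi f)=\frac1{1-t}\sum_{uv\in E}\phi\big(\one_{u\nlr v}\,\hat f_\omega(\cC_u,\cC_v)^2\big)\le C\SQ j^2\,\cE(f)+Cne^{-j}.
\]
The Dirichlet form of the single-bond dynamics is at most $\cD$. So Theorem~\ref{thm:main} gives $\Var_\phi(\Pi f)\le C\TT\log n\cdot\cD(\Pi f)$. Let $\delta:=\eps^2/(2M)$ and take $j$ to be a large multiple of $\log(n/\delta)$, rounded up. Since $\TT\le n^2$, \eqref{eq:SWform} yields
\[
\Var_\mu(f)\le\Lambda\,\cE(f)+\delta,\qquad\text{where }\Lambda:=C\TT\SQ\log^3(n/\delta)\ge1.
\]
The spectrum of $P$ lies in $[0,1]$, so $\Var_\mu(Pf)\le\Var_\mu(f)-\cE(f)$. Therefore
\[
\Var_\mu(Pf)-\delta\le(1-1/\Lambda)\big(\Var_\mu(f)-\delta\big).
\]
As $\|Pf\|_\infty\le1$, we may iterate. We find that $\Var_\mu(P^kf)\le\delta+e^{-k/\Lambda}\le\eps^2/M$ for $k\ge\Lambda\log(1/\delta)$. Both assertions now follow from the Cauchy--Schwarz inequality. For the second, use $|\nu(P^kf)-\mu(f)|^2\le M\Var_\mu(P^kf)$.
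\end{proof}

\section{Estimating the entropy of monotone functions}\label{sec:entropy}

We turn to Theorem~\ref{thm:main}. Call a function of $\omega$ \emph{monotone} if it is increasing or decreasing. For $h\ge0$ write $\Ent(h):=\phi(h\log h)-\phi(h)\log\phi(h)$. The proof is organized around three lemmas.

\medskip\noindent{\bf Clusters are thin.}
We measure clusters with the two-point function, setting
\[
W(\omega):=\max_{x\in V}\ \max_{\cC}\ \sum_{z\in\cC}g(x,z).
\]
The function $W$ is increasing, and opening an edge at most doubles it.

\begin{lemma}\label{lem:thin}
For all $K>0$, $\phi(W>K)\le2n\exp\big(-K^2/(2\TT)\big)$.
\end{lemma}

\medskip\noindent{\bf Covariances next to a partly explored cluster.}
We shall reveal $\omega$ one cluster at a time. The revealed part of the current cluster then acts as a single vertex $\rho$ of possibly high degree, and connections through $\rho$ can greatly increase the two-point function. For increasing functions, the next lemma provides a version of \eqref{eq:swap2} in which only the original two-point function $g$ appears.

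\begin{lemma}\label{lem:wired}
Let $H$ be obtained from a subgraph of $G$ by identifying a non-empty set of vertices to a single vertex $\rho$, keeping loops and multiple edges. Let $y\ne\rho$ be a vertex of $H$. Every increasing function $F$ satisfies
\[
0\le\Cov_{\phi_H}(F,\one_{\rho\lr y})\le2\sum_{v\ne\rho}g(v,y)\sum_{b\in E(H):\,b\ni v}\phi_H\big(\nabla_bF\cdot\one_{\rho\lr v}\big).
\]
\end{lemma}

\medskip\noindent{\bf A logarithmic Sobolev inequality.}
Summing the previous bound along the exploration gives the key estimate.

\begin{lemma}\label{lem:LSI}
For every monotone $F\ge0$ and every $K\ge1$,
\[
\Ent(F^2)\le CK^2\,\cD(F)+Cn^2\,\phi\big(F^2\one_{W>K/2}\big).
\]
\end{lemma}

We first deduce the theorem, and prove the lemmas afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(P_s)$ be the semigroup of the single-bond dynamics. Let $q_e\in\{t,p\}$ be the conditional probability that $e$ is open given the other edges. The Dirichlet form is $\sum_e\phi\big(q_e(1-q_e)(\nabla_eF)^2\big)\ge c\,\cD(F)$. Since $q_e$ is increasing in $\omega$, the semigroup preserves increasing functions and decreasing functions.

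\smallskip\emph{Convergence from the empty configuration.}
By reversibility, the density of $\nu_s$ with respect to $\phi$ is $h_s=P_sh_0$, where $h_0=\one_{\omega=\emptyset}/\phi(\emptyset)$. Hence $h_s$ is decreasing, as in \cite{PW}. By the FKG inequality,
\[
\phi(h_s\one_{W>K/2})\le\phi(W>K/2).
\]
Take $K^2$ to be a large multiple of $\TT\log(n/\eps)$. Lemmas~\ref{lem:thin} and~\ref{lem:LSI} then give $\Ent(h_s)\le CK^2\cD(\sqrt{h_s})+\eps^2$. Using $(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2$, we get for $s>0$
\[
\frac{d}{ds}\Ent(h_s)=-\sum_e\phi\big(q_e(1-q_e)\,\nabla_eh_s\,\nabla_e\log h_s\big)\le-c\,\cD(\sqrt{h_s})\le-\frac c{K^2}\big(\Ent(h_s)-\eps^2\big).
\]
Also $\Ent(h_0)=-\log\phi(\emptyset)\le Cn$. Thus $\Ent(h_s)\le2\eps^2$ for $s\ge CK^2\log(n/\eps)$, and Pinsker's inequality gives the claimed bound.

\smallskip\emph{Relaxation time.}
Let $\lambda$ be the spectral gap. For increasing $F$, the increasing functions $e^{\lambda s}P_s(F-\phi(F))$ converge, as $s\to\infty$, to the projection of $F$ on the eigenspace of $\lambda$. Increasing functions span all functions, so this eigenspace contains a non-zero increasing function. It therefore suffices to prove $\Var_\phi(F)\le C\TT\log n\cdot\cD(F)$ for increasing $F$. Subtract a median and treat the positive and negative parts separately. We are left to show that
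\begin{equation}\label{eq:half}
\phi(F^2)\le C\TT\log n\cdot\cD(F)\qquad\text{for monotone }F\ge0\text{ with }\phi(F>0)\le\tfrac12.
\end{equation}

We use dyadic slicing, as in \cite{BCLS}. For $k\in\Z$ let
\[
F_k:=\min\big((F-2^k)_+,2^k\big),\qquad\alpha_k:=\phi(F>2^k)\le\tfrac12.
\]
Each $F_k$ is monotone, and $\sum_k\cD(F_k)\le\cD(F)$. Suppose that $\alpha_k>0$. The function $F_k$ vanishes outside an event of probability $\alpha_k$, so Jensen's inequality gives
\[
\Ent(F_k^2)\ge\phi(F_k^2)\log(1/\alpha_k)\ge4^k\alpha_{k+1}\log(1/\alpha_k).
\]
Apply Lemma~\ref{lem:LSI} to $F_k$, with $K^2$ a large multiple of $\TT\log(n/\alpha_k)$. By Lemma~\ref{lem:thin}, the last term there is at most $4^k\alpha_k(\log2)/8$. Dividing by $\log(1/\alpha_k)\ge\log2$ yields
\[
4^k\alpha_{k+1}\le C\TT\log n\cdot\cD(F_k)+\tfrac18\,4^k\alpha_k.
\]
This also holds when $\alpha_k=0$. Summing over $k$, the finite quantity $\Sigma:=\sum_k4^k\alpha_k$ satisfies $\Sigma/4\le C\TT\log n\cdot\cD(F)+\Sigma/8$. Since $\phi(F^2)\le4\Sigma$, this proves \eqref{eq:half}.
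\end{proof}

\subsection{Proof of Lemma~\ref{lem:thin}}

Fix $x\in V$ and $\lambda>0$, and write $g(x,\cC):=\sum_{z\in\cC}g(x,z)$. Averaging over the signs of the clusters and using \eqref{eq:newman},
\[
\tfrac12\phi\big(e^{\lambda\max_\cC g(x,\cC)}\big)\le\phi\Big(\prod_\cC\cosh\big(\lambda g(x,\cC)\big)\Big)=\mu\big(e^{\lambda\sum_zg(x,z)\sigma_z}\big)\le e^{\lambda^2g^3(x,x)/2}\le e^{\lambda^2\TT/2}.
\]
Now apply Markov's inequality with $\lambda=K/\TT$ and sum over $x$. \qed

\subsection{Proof of Lemma~\ref{lem:wired}}

The lower bound is the FKG inequality. For the upper bound we use a variant of the backbone expansion of Aizenman and Fern\'andez \cite{AF}. We first reduce the degrees to at most three, which forces the backbone to be a simple path that never returns to $\rho$.

Add a vertex $y^*$ and join it to $y$ by an \emph{auxiliary} edge. Then replace each vertex $v\notin\{\rho,y^*\}$ of degree $k\ge1$ by a path of $k$ \emph{copies} of $v$, joined by auxiliary edges, and attach the $k$ edges at $v$ to distinct copies. Give the auxiliary edges weight $1$ and call the resulting multigraph $H^*$. Under $\phi_{H^*}$ the auxiliary edges are open and the original edges have law $\phi_H$. We regard $F$ as a function on $H^*$ which ignores the auxiliary edges.

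For a subgraph $\Gamma$ and a simple path $\gamma$, let $\Gamma-\gamma$ be obtained from $\Gamma$ by deleting all edges which touch a vertex of $\gamma$ other than $\rho$. For a simple path $\gamma$ starting at $\rho$, let $\zeta_\gamma$ be a random even subgraph $\zeta$ of $H^*-\gamma$, chosen with probability proportional to $t^\zeta$. Set
\[
m(\gamma):=t^\gamma\,\frac{Z(H^*-\gamma)}{Z(H^*)},\qquad a(\gamma):=\E\,\overline F(\gamma\cup\zeta_\gamma).
\]
The path of length zero has $a(\gamma)=\phi_H(F)$.

Suppose that $\partial\eta=\{\rho,y^*\}$. Then $y^*$ has degree $1$ in $\eta$, and all other vertices except $\rho$ have degree $0$ or $2$. Hence $\eta$ is, in a unique way, the union of a simple path $\gamma$ from $\rho$ to $y^*$ and an even subgraph of $H^*-\gamma$. By Lemma~\ref{lem:even},
\begin{equation}\label{eq:backbone}
\Cov_{\phi_H}(F,\one_{\rho\lr y})=\sum_{\gamma:\rho\to y^*}m(\gamma)\big(a(\gamma)-\phi_H(F)\big).
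\end{equation}
We shall telescope the difference along $\gamma$, using two claims.

\begin{claim}\label{cl:step}
Let $\gamma'$ be a simple path from $\rho$ with last edge $b$, and let $\gamma''$ be $\gamma'$ without that edge. Then
\[
a(\gamma')-a(\gamma'')\le\delta(\gamma'):=\E\,\overline{\nabla_bF}(\gamma'\cup\zeta_{\gamma'}).
\]
\end{claim}

\begin{proof}
By Lemma~\ref{lem:even}, $\zeta_\gamma\cup\xi$ has law $\psi_{H^*-\gamma}$. As $H^*-\gamma'$ is a subgraph of $H^*-\gamma''$ and $F$ is increasing, \eqref{eq:holley} gives $a(\gamma'')\ge\E\,\overline F(\gamma''\cup\zeta_{\gamma'})$. The claim follows since $F(\omega\cup\{b\})-F(\omega)\le\nabla_bF(\omega)$.
\end{proof}

\begin{claim}\label{cl:continue}
Let $\gamma'$ be a simple path from $\rho$ whose last edge is not auxiliary, and which ends at a copy $z$ of $v$. The sum of $m(\gamma)$ over the simple paths $\gamma:\rho\to y^*$ extending $\gamma'$ is at most $2g(v,y)\,m(\gamma')$.
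\end{claim}

\begin{proof}
Let $\Gamma:=H^*-\gamma'$, and let $\Gamma_0$ be $\Gamma$ with the edges at $\rho$ deleted. An extension first follows one of at most two auxiliary edges from $z$ to another copy $z'$ of $v$. It then follows a simple path $\pi$ from $z'$ to $y^*$ in $\Gamma_0$. Its weight is
\[
m(\gamma)=m(\gamma')\,t^\pi\,\frac{Z(\Gamma-\pi)}{Z(\Gamma)}.
\]
By Lemma~\ref{lem:even}, adding an edge $e=ww'$ to a graph $\Gamma'$ multiplies $Z(\Gamma')$ by $1+t_e\phi_{\Gamma'}(w\lr w')$. This factor increases with $\Gamma'$. Add the edges of $\Gamma_0$ which touch $\pi$, one at a time, both to $\Gamma_0-\pi$ and to the larger graph $\Gamma-\pi$. The first becomes $\Gamma_0$ and the second becomes a subgraph of $\Gamma$. Therefore
\[
\frac{Z(\Gamma-\pi)}{Z(\Gamma)}\le\frac{Z(\Gamma_0-\pi)}{Z(\Gamma_0)}.
\]
For fixed $z'$, the union of $\pi$ and an even subgraph of $\Gamma_0-\pi$ has boundary $\{z',y^*\}$ and determines $\pi$. So Lemma~\ref{lem:even} gives
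\[
\sum_\pi t^\pi\,\frac{Z(\Gamma_0-\pi)}{Z(\Gamma_0)}\le\phi_{\Gamma_0}(z'\lr y^*)\le g(v,y).
\]
The last inequality holds by monotonicity in the graph, because deleting $\rho$ from $H^*$ and contracting the auxiliary edges leaves a subgraph of $G$.
\end{proof}

Note that $\delta(\gamma')\ge0$, with equality if the last edge of $\gamma'$ is auxiliary. Thus \eqref{eq:backbone} and the two claims imply
\[
\Cov_{\phi_H}(F,\one_{\rho\lr y})\le2\sum_{v\ne\rho}g(v,y)\sum_{b\in E(H):\,b\ni v}\ \sum_{\gamma'}m(\gamma')\delta(\gamma').
\]
Here $\gamma'$ runs over the simple paths from $\rho$ which end by traversing $b$ to reach the copy $z$ of $v$ attached to $b$. The union of $\gamma'$ and an even subgraph of $H^*-\gamma'$ has boundary $\{\rho,z\}$. It determines $\gamma'$, by following the edges from $z$ until $\rho$ is reached. As $\nabla_bF\ge0$, Lemma~\ref{lem:even} bounds the innermost sum by $\phi_H(\nabla_bF\cdot\one_{\rho\lr v})$. \qed

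\subsection{Proof of Lemma~\ref{lem:LSI}}

We decompose the entropy along a martingale, as in the method of Lu and Yau \cite{LY}, but reveal the edges in an adaptive order. Choose a root vertex, and call the set of vertices joined to it by revealed open edges the \emph{active set}. As long as some unrevealed edge touches the active set, reveal one such edge. When none is left, the active set is a complete cluster, and we choose a new root among the endpoints of unrevealed edges. All choices follow a fixed rule.

For $0\le i<|E|$, let $e_i=x_iy_i$ be the edge revealed after the first $i$ edges, with $x_i$ in the active set. Let $\phi_i$ and $\Cov_i$ refer to the conditional law given the first $i$ revealed edges. Under $\phi_i$, the unrevealed edges follow the random-cluster measure on a multigraph $H$ as in Lemma~\ref{lem:wired}, in which the active set is identified to $\rho$.

Put $h:=F^2$, $h_i:=\phi_i(h)$ and $a_i:=|\Cov_i(h,\one_{e_i\in\omega})|$. Note that $a_i\le h_i$. The $\phi_i$-probability that $e_i$ is open lies in $[t,p]$. Using $\log x\le x-1$, and omitting terms with $h_i=0$,
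\begin{equation}\label{eq:martingale}
\Ent(h)=\sum_i\phi\Big(h_{i+1}\log\frac{h_{i+1}}{h_i}\Big)\le\sum_i\phi\Big(\frac{(h_{i+1}-h_i)^2}{h_i}\Big)\le C\sum_i\phi\Big(\frac{a_i^2}{h_i}\Big).
\end{equation}

To bound $a_i$, consider $X:=\one_{e_i\in\omega}-\frac p2\one_{x_i\lr y_i}$. Given all edges other than $e_i$, its mean is $p-\frac p2$ if these edges connect $x_i$ to $y_i$, and $t(1-\frac p2)$ otherwise. Both values equal $p/2$. Hence $|\Cov_i(h,X)|\le\phi_i(|\nabla_{e_i}h|)$. The covariance of $h$ with $\one_{x_i\lr y_i}$ vanishes if $y_i$ is active. Otherwise it is bounded by Lemma~\ref{lem:wired}, applied to $h$ or to $-h$. Replace $y_i$ by $x_i$ using \eqref{eq:neighbour}, and absorb the contribution of $X$ in the term $v=x_i$. This gives
\begin{equation}\label{eq:influence}
a_i\le C\phi_i\Big(\sum_{v\in\cC_{x_i}}g(x_i,v)\sum_{b\in E:\,b\ni v}|\nabla_bh|\Big).
\end{equation}

Define
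\[
D_i:=\phi_i\Big(\one_{W\le K}\sum_{v\in\cC_{x_i}}g(x_i,v)\sum_{b\ni v}(\nabla_bF)^2\Big),\qquad
U_i:=\phi_i\Big(\one_{W>K}\sum_{b\in E}|\nabla_bh|\Big).
\]
On the event $\{W\le K\}$, insert $|\nabla_bh|\le2F|\nabla_bF|+(\nabla_bF)^2$ in \eqref{eq:influence}. On this event the weights $g(x_i,v)$ sum to at most $K$, so the Cauchy--Schwarz inequality gives
\[
a_i\le C\sqrt{Kh_iD_i}+C(D_i+U_i).
\]
If the first term on the right is the larger, then $a_i^2/h_i\le CKD_i$. Otherwise $a_i^2/h_i\le a_i\le C(D_i+U_i)$. In both cases,
\begin{equation}\label{eq:onestep}
a_i^2/h_i\le C(KD_i+U_i).
\end{equation}

Each vertex occurs as $x_i$ at most $\Delta$ times. Therefore
\[
\sum_i\phi(D_i)=\phi\Big(\one_{W\le K}\sum_{v\in V}\sum_{b\ni v}(\nabla_bF)^2\sum_{i:\,x_i\in\cC_v}g(v,x_i)\Big)\le2\Delta K\,\cD(F).
\]
For $U_i$ we use the three bounds
\[
|\nabla_bh(\omega)|\le h(\omega)+h(\omega\oplus\{b\}),\qquad\phi(\omega)\le C\phi(\omega\oplus\{b\}),\qquad W(\omega\oplus\{b\})\ge W(\omega)/2.
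\]
They give $\phi(U_i)\le C|E|\,\phi(h\one_{W>K/2})$. Substituting these estimates and \eqref{eq:onestep} into \eqref{eq:martingale} completes the proof. \qed

\section{Discussion and open questions}\label{sec:discussion}

\noindent{\bf Initial configurations.}
Theorem~\ref{thm:SW} is weaker in form than Theorem~\ref{thm:main}. It gives neither a polylogarithmic bound on the inverse spectral gap of $P$ nor convergence from a fixed initial configuration. The Swendsen--Wang algorithm is not monotone, so we cannot rule out that a trajectory started far from equilibrium keeps meeting thick clusters or large contact numbers. We expect polylogarithmic mixing from independent uniform spins in high dimensions. From the fully ordered configuration, the behaviour on the complete graph \cite{LNNP} suggests that a power of $L$ is needed. We also do not know whether the factor $\log n$ in the relaxation time of Theorem~\ref{thm:main} can be removed.

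\medskip\noindent{\bf Boundary conditions.}
Free boundary conditions enter only through \eqref{eq:IR}. On a critical high-dimensional torus the two-point function is expected to level off at order $n^{-1/2}$, and then $\TT$ is of order $n^{1/2}$. Our results are thus consistent with polynomial slowing down on tori, where simulations are usually run. They suggest that such slowing down is caused by the zero mode of the torus and not by the critical fluctuations of the bulk.

\medskip\noindent{\bf Lower dimensions.}
For a critical box of side $L$, Theorem~\ref{thm:main} gives a relaxation time of $O(L\log L)$ when $d=5$, and Theorem~\ref{thm:SW} gives $L^{1+o(1)}$ steps when $d=7$. Theorem~\ref{thm:local} suggests that polylogarithmic bounds hold for both algorithms in all dimensions $d\ge5$. Our results say nothing of this kind for $d=3,4$. In dimension three the specific heat is predicted to diverge polynomially, so the Li--Sokal bound should rule out such bounds there; see also the concluding remarks of \cite{FGZ}.

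\medskip\noindent{\bf Random surfaces and spin $O(n)$ models.}
The cluster algorithms reviewed in \cite{CP} reflect embedded Ising spins, and \eqref{eq:bessel} and the first identity in \eqref{eq:merge} have direct counterparts for them. What is missing is an analogue of Theorem~\ref{thm:main} which also controls the amplitudes, for instance the distances of a random surface from the reflection level. It would be interesting to know whether these algorithms, combined with local updates, also avoid critical slowing down in high dimensions.

\end{document}
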